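\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
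\numberwithin{equation}{section}
\title[Propagator asymptotics in the forbidden region]{Semi-classical propagator asymptotics in the classically forbidden region}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the semi-classical Schr\"odinger propagator in $d\in\NN$ dimensions between coherent states which are not joined by a classical orbit. The potential depends on time and is entire in the space variables. Such tunneling amplitudes have long been expected to be given by complex solutions of Newton's equation. We prove this, at any finite time and for almost all pairs of phase space points, for a dense $G_\delta$-set of potentials depending smoothly on time. We also prove it almost surely for any given potential of our class shaken by an arbitrarily weak Brownian motion. The amplitude is the exponential of the action of one complex trajectory times a complete asymptotic series, whose leading term is explicit up to a non-zero integer. No integrability, symmetry, or smallness is assumed.
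\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent
Let $d,d_*\in\NN$ and $T>0$. The semi-classical Schr\"odinger operator with potential $V$ and spin term $\Sigma$ acts in $L^2(\RR^d,\CC^{d_*})$ as
\begin{equation}\label{def-H}
H_h(t):=-\tfrac{h^2}{2}\Delta+V(t,x)+h\,\Sigma(t,x)\,,\qquad t\in[0,T],\;h\in(0,1]\,.
\end{equation}
We denote its unitary propagator by $U_h(t,s)$, so that $ih\partial_tU_h=H_h(t)U_h$. For $r>0$, we introduce the tube $\TT_r:=\{z\in\CC^d:|\Im z|_\infty<r\}$ and write $\|V\|_r$ for the supremum of $|V|$ on $[0,T]\times\TT_r$. Products $z\cdot w$ and $z^2=z\cdot z$ of complex vectors are bilinear.

\begin{hypothesis}\label{hyp-V}
The function $V(t,\cdot\,)$ is entire, real on $\RR^d$, and bounded on every tube. It depends continuously on $t\in[0,T]$ in the supremum norm of every tube.
\end{hypothesis}

\noindent
These potentials form a Fr\'echet space $\sV$ with norms $\|\cdot\|_r$. Those which are smooth in $t$ with respect to the same norms form a Fr\'echet space $\sV^\infty$ with semi-norms $\|\partial_t^jV\|_r$. We set $\sV_\CC:=\sV+i\sV$. The matrix $\Sigma$ always has entries in $\sV_\CC$ and is hermitian for real $x$. The results are already new for $\Sigma=0$.

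Let $\rho=(\rho_-,\rho_+)\in\RR^{4d}$ be a pair of phase space points, $\rho_\pm=(x_\pm,p_\pm)$, and put
$$
\beta_\pm(z):=\mp p_\pm\cdot(z-x_\pm)+\tfrac i2(z-x_\pm)^2.
$$
The transition amplitude from the coherent state at $\rho_-$ to the one at $\rho_+$ is the $(d_*\times d_*)$-matrix
\begin{equation}\label{def-K}
K_h(\rho):=(\pi h)^{-d/2}\int_{\RR^d}e^{i\beta_+(x)/h}\,\big(U_h(T,0)\,e^{i\beta_-/h}\big)(x)\,dx\,.
\end{equation}
It is exponentially small unless the classical flow carries $\rho_-$ to $\rho_+$. We want to find its asymptotics, for fixed $\rho$, in this forbidden case.

By a \emph{trajectory} we mean a solution $q:[0,T]\to\CC^d$ of
\begin{gather}
\ddot q=-\nabla V(t,q)\,,\label{Newton}\\
\dot q(0)-iq(0)=p_--ix_-\,,\qquad\dot q(T)+iq(T)=p_++ix_+\,.\label{BC}
\end{gather}
Its action is
$$
S(q):=\beta_-(q(0))+\int_0^T\big(\tfrac12\dot q^2-V(t,q)\big)\,dt+\beta_+(q(T))\,.
$$
Along $q$ we solve the Jacobi equation and the spin transport equation,
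\begin{align}
\ddot J&=-V_{xx}''(t,q)\,J\,,&J(0)&=1\,,\quad\dot J(0)=i\,,\nonumber\\
\dot\fs&=-i\Sigma(t,q)\,\fs\,,&\fs(0)&=1\,,\label{spin}
\end{align}
and we set $\cJ(q):=\det\big[\frac12(J(T)-i\dot J(T))\big]$. Our first main result is the following.

\begin{theorem}\label{thm-generic}
For every $V$ in a dense $G_\delta$-subset of $\sV^\infty$, there is an open set $O\subset\RR^{4d}$, whose complement has Lebesgue measure zero, with the following property. For every $\rho\in O$, there exist a trajectory $q$ with $\cJ(q)\ne0$ and an integer $\nu\ne0$ such that, for every $\Sigma$ and as $h\searrow0$,
\begin{equation}\label{asymp}
K_h(\rho)=\frac{\nu\,e^{iS(q)/h}}{\cJ(q)^{1/2}}\,\big(\fs(T)+\bigO(h)\big)\,.
\end{equation}
The last factor has an asymptotic expansion to all orders in $h$, locally uniformly on $O$.
\end{theorem}

\begin{proof}
See Subsection~\ref{ssec-generic}, where Proposition~\ref{prop-Gauss} and Lemma~\ref{le-wall} are combined.
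\end{proof}

\noindent
The second result applies to any prescribed potential, once it is shaken a little.

\begin{theorem}\label{thm-shaken}
Let $V$ fulfill Hypothesis~\ref{hyp-V}, let $\kappa>0$, and let $g$ be a standard Brownian motion in $\RR^d$. Then the conclusion of Theorem~\ref{thm-generic} holds almost surely for the potential $V(t,x-\kappa g(t))$.
\end{theorem}

\begin{proof}
This is deduced from Proposition~\ref{prop-Gauss} in Subsection~\ref{ssec-shaken}.
\end{proof}

\begin{remark}\label{rem-main}
(i) Since $\fs(T)$ is invertible, the tunneling exponent $-\lim_{h\searrow0}h\log\|K_h(\rho)\|$ exists on $O$ and equals $\Im S(q)$. The existence of a solution of \eqref{Newton}--\eqref{BC} is also part of the assertion. It is not obvious, because complex solutions of \eqref{Newton} can blow up in finite time.

\smallskip\noindent
(ii) There may be many trajectories. The proofs select one by a variational principle which takes the place of the Agmon distance: $\Im S(q)$ is the maximum, over all deformations of the contour of a time-sliced path integral, of the minimum of the imaginary part of the action on that contour. See Proposition~\ref{prop-saddle}.

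\smallskip\noindent
(iii) We prove nothing about an unperturbed time-independent potential. There, \eqref{asymp} should not be expected to hold in general with $q$ defined on the real interval $[0,T]$. Indeed, computations for the (meromorphic) Rosen--Morse barrier \cite{FJP} indicate that a singularity of the relevant solution can cross this interval, after which the boundary value problem is no longer solved. Our theorems show that generic time dependence removes this obstruction.

\smallskip\noindent
(iv) The results apply to the Dirac equation in fields traveling at the speed of light. Let $\alpha_0,\dots,\alpha_{d+1}$ be Dirac matrices and $D:=\alpha_0-ih\sum_{j=1}^d\alpha_j\partial_{x_j}$. If $ih\partial_t\psi=H_h\psi$ with $\Sigma=0$, and $\alpha_{d+1}\psi=-\psi$, then $\Psi(t,x,y):=e^{-it/h}((1+D)\psi)(t-y,x)$ solves
$$
ih\partial_t\Psi=\big(D-ih\alpha_{d+1}\partial_y+(1-\alpha_{d+1})V(t-y,x)\big)\Psi\,.
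$$
General Dirac operators are not treated here.\hfill$\Diamond$
\end{remark}

\begin{example}
Hypothesis~\ref{hyp-V} admits trigonometric polynomials, Gaussian wells and barriers, and Gaussian pair interactions of any number of particles, with coefficients that are continuous in time and of any size. In particular, Theorem~\ref{thm-shaken} covers the driven pendulum $V=(a+b\cos t)\cos x$ in its chaotic regime. For $V=0$ and $\Sigma=0$ we have $\cJ=(1+iT/2)^d$, and \eqref{asymp} holds with $\nu=1$ and no error.\hfill$\Diamond$
\end{example}

\noindent
The starting point of this article is the work of Matte and Warmt \cite{MW}. They write the exponentially small Green kernel of a Dirac operator as the product of an exponential, a Jacobi determinant, and a spin transport, all attached to one orbit with imaginary momentum. As in the theory of multiple wells \cite{HS,Si}, that orbit is found by minimizing a \emph{real} action. When the action is complex there is nothing to minimize. That forbidden amplitudes should nevertheless be given by complex trajectories is a basic principle of semi-classical physics \cite{BB,Mi}. For coherent states the expected formula goes back to Klauder \cite{Kl}; see also \cite{Ba,HHL}. Thus the form of \eqref{asymp} is not new. Which trajectories contribute has been studied by formal Picard--Lefschetz theory \cite{Fe,TK,Wi} and by complex dynamics, surveyed in \cite{Sh}.

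The rigorous results we know are of three kinds. Wave packet methods and analytic microlocal analysis \cite{HJ,Sj1} describe the evolution up to errors $e^{-c/h}$ with some $c>0$, and so determine $K_h$ only near the classical orbit. The exact WKB method \cite{DDP} is global, but rests on ordinary differential equations. Finally, there is the saddle point theory of finite-dimensional integrals with algebraic data \cite{BMP,Ph}, where the main difficulty is caused by critical points at infinity. To our knowledge, \eqref{asymp} has not been proved before, at arbitrary times and at arbitrary distance from the classical orbit, for a general class of non-integrable flows.

The proof is organized as follows. In Section~\ref{sec-int} we write $K_h$ as a finite-dimensional integral, using a complex version of Fujiwara's short-time kernels \cite{Fu} which is derived in the appendix. In Section~\ref{sec-minimax} we optimize the contour inside a tube of width $R$. The resulting minimax level depends subharmonically on parameters. Its derivatives therefore obey a weak type estimate, which is \emph{independent of $R$ and of the number of time slices}. Section~\ref{sec-saddle} shows that \eqref{asymp} holds, apart from a null set, whenever the minimax is attained away from the edge of the tube. In Section~\ref{sec-conf} we show that a path reaching the edge would produce a large derivative with respect to the potential, which contradicts the weak type estimate for large $R$. Gaining compactness from the differentiability of a minimax level is the idea of Struwe's monotonicity trick \cite{St}, with subharmonicity now in the role of monotonicity. We pass from one parameter to infinitely many by the Gaussian rotation of Maurey and Pisier \cite{Pi}.

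\section{Reduction to a finite-dimensional integral}\label{sec-int}

\subsection{Short-time kernels}

The next lemma is proved in Appendix~\ref{app-short}.

\begin{lemma}\label{le-short}
For all $r,b\ge1$, there is $\tau_0>0$ such that the following holds, uniformly for $V\in\sV_\CC$ with $\|V\|_{r+4}<b$ and for intervals $I=[t',t'']\subset[0,T]$ of length $0<\tau\le\tau_0$.

\smallskip\noindent
(i) Let $x,y\in\TT_{r+2}$ and let $\gamma_0:I\to\CC^d$ be the affine path from $y$ to $x$. Exactly one solution $\gamma$ of \eqref{Newton} runs from $y$ to $x$ and satisfies $|\gamma-\gamma_0|\le1$. In fact $|\gamma-\gamma_0|\le1/2$. Its action $S_I(x,y):=\int_I(\frac12\dot\gamma^2-V(t,\gamma))\,dt$ is holomorphic in $(x,y,V)$, and
\begin{equation}\label{S-short}
S_I(x,y)=\frac{(x-y)^2}{2\tau}-\int_IV(t,\gamma_0)\,dt+\bigO(\tau^3)\,.
\end{equation}
(ii) If $V\in\sV$, then $U_h(t'',t')$ has the integral kernel
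$$
(2\pi ih\tau)^{-d/2}\,e^{iS_I(x,y)/h}\,a_I(x,y;h)\,.
$$
Here $a_I$ is holomorphic on $\TT_r\times\TT_r$ and smooth in $h\in[0,1]$, and each $\partial_h^ja_I$, $j\ge0$, is bounded. Moreover, $a_I(x,y;0)=\det(-\tau\partial_x\partial_yS_I)^{1/2}\,\fs_I$, where $\fs_I$ is the transport \eqref{spin} along $\gamma$ from $t'$ to $t''$. The bounds on $a_I$ depend on $\Sigma$, but $\tau_0$ does not.
\end{lemma}

\noindent
The first variation of the action gives, as usual,
\begin{equation}\label{var}
\nabla_xS_I=\dot\gamma(t'')\,,\quad\nabla_yS_I=-\dot\gamma(t')\,,\quad
d_VS_I(W)=-\int_IW(t,\gamma)\,dt\,.
\end{equation}

\subsection{The discretized action and its contour}\label{ssec-contour}

We fix $R\ge2$ and $M,b\ge1$ and consider complex data in the open set
$$
\sP:=\big\{(V,\rho)\in\sV_\CC\times\CC^{4d}:\ \|V\|_{R+6}<b,\ |\rho|<b\big\}.
$$
We divide $[0,T]$ by the points $t_j=j\tau$, $\tau=T/n$, and write $S_j$, $a_j$ for the functions belonging to $[t_{j-1},t_j]$. Here $n$ is so large that Lemma~\ref{le-short} applies with $r=R+2$ and that the $n$ error terms in \eqref{S-short} add up to at most $1$ in modulus. Let $m:=d(n+1)$. On the convex domain $\Omega:=\TT_{R+1}^{\,n+1}\subset\CC^m$ we define $a:=a_n\cdots a_1$ and
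$$
\Phi(z):=\beta_-(z_0)+\sum_{j=1}^nS_j(z_j,z_{j-1})+\beta_+(z_n)\,.
$$
Completing the square gives $\Im\beta_\pm\ge-|\rho_\pm|^2$ on $\RR^d$. Hence
\begin{equation}\label{real-bd}
-\Im\Phi\le T\sup_{[0,T]\times\RR^d}|V|+1+|\rho|^2\qquad\text{on }\RR^m.
\end{equation}
It is essential that this bound involves neither $R$ nor $n$. The unspecified constants in the rest of this subsection and in Lemmata~\ref{le-PS} and~\ref{le-der} may depend on $R,M,b,n$, and are uniform on $\sP$.

Define real symmetric matrices by $z\cdot Az=\sum_j(z_j-z_{j-1})^2/\tau$ and $z\cdot Ez=z_0^2+z_n^2$. By \eqref{S-short} and Cauchy's estimates we have, for $z=u+iy\in\Omega$,
\begin{equation}\label{Phi-large}
\Phi'(z)=(A+iE)u+\bigO(1)\,,\qquad\Im\Phi(z)=y\cdot Au+\bigO(1+|Eu|^2)\,.
\end{equation}
Clearly $Au=Eu=0$ implies $u=0$. So we may put $\mathbf e(u):=(A-iE)u/|(A+iE)u|$, for $u\in\RR^m\setminus\{0\}$. Given $L>0$, we introduce the $m$-chains
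\begin{align*}
\Gamma&:=\{u\in\RR^m:|u|\le L\}+\{u+is\,\mathbf e(u):|u|=L,\ 0\le s\le1\}\,,\\
\Gamma_\infty&:=\{u+i\mathbf e(u):|u|\ge L\}\,,
\end{align*}
oriented so that $\Gamma+\Gamma_\infty$ is a deformation of $\RR^m$, and the cycle $\sigma:=\partial\Gamma$. They do not depend on $(V,\rho)$. Apart from $\Gamma_\infty$, all chains below are finite smooth singular chains with integer coefficients.

\begin{lemma}\label{le-contour}
There are $L,c_1>0$ such that, for all data in $\sP$,
\begin{equation}\label{contour}
\Im\Phi\ge\inf_{\RR^m}\Im\Phi\ \text{ on }\Gamma\,,\qquad
\Im\Phi\ge M+1+c_1|z|\ \text{ on }\Gamma_\infty\,.
\end{equation}
If the data are real and $\Gamma'$ is any chain in $\Omega$ with $\partial\Gamma'=\sigma$, then
\begin{equation}\label{K-int}
K_h(\rho)=(\pi h)^{-d/2}(2\pi ih\tau)^{-nd/2}\int_{\Gamma'+\Gamma_\infty}e^{i\Phi(z)/h}\,a(z;h)\,dz\,.
\end{equation}
\end{lemma}

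\begin{proof}
By \eqref{Phi-large} we have $\frac d{ds}\Im\Phi(u+is\,\mathbf e(u))=|(A+iE)u|+\bigO(1)$, for $s\in[0,1]$. Together with \eqref{real-bd} this gives \eqref{contour}, for large $L$. Next, we factorize $U_h(T,0)$ in \eqref{def-K} and insert $e^{-\ve x^2}$ at the times $t_0,\dots,t_n$. These multiplication operators converge strongly to the identity. Thus $K_h$ is the limit, as $\ve\searrow0$, of the right hand side of \eqref{K-int} with contour $\RR^m$ and an extra factor $e^{-\ve z^2}$. For $\ve>0$, Stokes' theorem moves the contour to $\Gamma+\Gamma_\infty$, and dominated convergence then removes the extra factor. Finally, $\Gamma-\Gamma'$ is a boundary, since $\Omega$ is convex.
\end{proof}

\subsection{A lower bound in the mean}

For real data we set
$$
\Lambda(V,\rho):=\limsup_{h\searrow0}\,h\log|K_h(\rho)|\in[-\infty,0]\,,
$$
where $K_h$ is the scalar amplitude with $d_*=1$ and $\Sigma=0$.

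\begin{lemma}\label{le-mean}
Let $V\in\sV$ satisfy $|\nabla V|\le B'$ on $[0,T]\times\RR^d$ and let $|\rho_-|\le B$. Then $\int_{|\rho_+|\le B}|\Lambda(V,\rho)|\,d\rho_+\le C$, where $C$ depends only on $B,B',d,T$.
\end{lemma}

\begin{proof}
Let $\psi$ be the evolved coherent state at time $T$. Heisenberg's equations bound $\|h\nabla\psi\|$ and $\|x\psi\|$ in terms of $B,B',d,T$. The measure $(2\pi h)^{-d}|K_h|^2d\rho_+$ is a probability measure with second moment $\|x\psi\|^2+\|h\nabla\psi\|^2+dh$. Hence a fixed ball contains half of its mass, and therefore a point $\rho_h$ with $|K_h|\ge h^{d/2}/C$.

The function $e^{p_+^2/2h}K_h$ is entire in $x_+-ip_+$, so that $h\log|K_h|+p_+^2/2$ is subharmonic on $\RR^{2d}$. We apply the mean value inequality on a ball of fixed radius about $\rho_h$ containing $\{|\rho_+|\le B\}$. Since $|K_h|\le1$, we get $\int_{|\rho_+|\le B}(-h\log|K_h|)\,d\rho_+\le C$. Fatou's lemma concludes the proof.
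\end{proof}

\section{The minimax level}\label{sec-minimax}

\subsection{A penalized height function and its critical points}

We keep the setting of Subsection~\ref{ssec-contour}. Let $P_0\ge0$ be a smooth convex function on $(-R-1,R+1)$ which vanishes on $[-R,R]$ and tends to infinity at both ends. We put $P(y):=\sum_{l=1}^mP_0(y_l)$ and
\begin{equation}\label{def-c}
F(z):=-\Im\Phi(z)+P(\Im z)\,,\qquad
c:=\inf_{\partial\Gamma'=\sigma}\ \max_{\Gamma'}F\,,
\end{equation}
where $\Gamma'$ runs through the chains in $\Omega$. The sublevel sets of $F$ are closed in $\CC^m$. Lemma~\ref{le-contour} shows that $F\le-M-1$ on $\sigma$, that
\begin{equation}\label{c-upper}
c\le T\sup_{[0,T]\times\RR^d}|V|+1+|\rho|^2,
\end{equation}
and that $\Lambda\le\max\{c,-M-1\}$, for real data. In particular,
\begin{equation}\label{c-lower}
\Lambda(V,\rho)\ge-M\quad\Longrightarrow\quad c\ge-M\,.
\end{equation}
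A critical point of $F$ on the level $c$ will be called a \emph{minimax point}. Writing $z=u+iy$, we have
\begin{equation}\label{gradF}
\nabla_uF=-\Im\Phi',\qquad\nabla_yF=-\Re\Phi'+\nabla P(y)\,.
\end{equation}

\begin{lemma}\label{le-PS}
For every $C_0>0$, the set $\{|F|\le C_0,\ |\nabla F|\le1\}$ lies in a compact subset of $\Omega$ which is independent of the data in $\sP$.
\end{lemma}

\begin{proof}
On this set \eqref{Phi-large} and \eqref{gradF} give $Eu=\bigO(1)$ and $Au=\nabla P(y)+\bigO(1)$. Consequently, $-F=y\cdot\nabla P(y)-P(y)+\bigO(1)$. Since $P$ is convex and vanishes on the unit ball, $y\cdot\nabla P(y)-P(y)\ge|\nabla P(y)|$. Hence $\nabla P(y)$ is bounded. So are then $Au$, $u$, and $P(y)\le y\cdot\nabla P(y)$.
\end{proof}

\noindent
For $z\in\Omega$, let $q_z$ be the path obtained by joining $z_0,\dots,z_n$ with the solutions of Lemma~\ref{le-short}(i). By \eqref{var},
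\begin{equation}\label{gradPhi}
\begin{aligned}
\nabla_{z_0}\Phi&=p_-+i(z_0-x_-)-\dot q_z(0)\,,\\
\nabla_{z_j}\Phi&=\dot q_z(t_j-0)-\dot q_z(t_j+0)\,,\qquad0<j<n\,,\\
\nabla_{z_n}\Phi&=\dot q_z(T)-p_++i(z_n-x_+)\,.
\end{aligned}
\end{equation}
At a critical point of $F$ all these vectors are \emph{real} by \eqref{gradF}, and the $j$-th one vanishes if $|\Im z_j|_\infty<R$. This suggests a definition. For real data, an \emph{$R$-broken trajectory} is a continuous, piecewise $C^2$ path $q:[0,T]\to\CC^d$ which solves \eqref{Newton} except at finitely many times and whose imaginary part $\eta$ has the following properties:
\begin{enumerate}
\item[(a)] $\eta\in C^1$ and $\dot\eta(T)=x_+-\Re q(T)$.
\item[(b)] $\dot q$ is continuous wherever $|\eta|_\infty<R$, and the second condition in \eqref{BC} holds if $|\eta(T)|_\infty<R$.
\item[(c)] $\max_t|\eta(t)|_\infty\ge R$.
\end{enumerate}
We have just proved the following.

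\begin{lemma}\label{le-crit}
Let the data be real and let $z$ be a critical point of $F$. If $|\Im z|_\infty<R$, then $q_z$ is a trajectory and $F(z)=-\Im S(q_z)$. Otherwise $q_z$ is an $R$-broken trajectory.
\end{lemma}

\subsection{Dependence on a complex parameter}

In this subsection $\theta\mapsto(V_\theta,\rho_\theta)\in\sP$ is a holomorphic curve on the strip $|\Im\theta|<1$. We write $F(z,\theta)$ and $c(\theta)$. The function $F$ is smooth and plurisubharmonic in $(z,\theta)$.

We need four classical facts. Let $X$ be a strict sublevel set of a continuous plurisubharmonic function on a convex domain in $\CC^N$, $N\ge2$. Then $X$ is Stein, and:
\begin{enumerate}
\item[(R1)] Polynomials are dense in the holomorphic functions on $X$, for locally uniform convergence.
\item[(R2)] Every class in $H^*(X;\CC)$ contains a closed holomorphic form.
\item[(R3)] Holomorphic functions on a hyperplane section of $X$ extend to $X$.
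\item[(R4)] $H_{N-1}(X;\ZZ)\cong H_N(\CC^N,X;\ZZ)$ has no torsion.
\end{enumerate}
See \cite[Chapters II, IV, VII]{Ho} for (R1)--(R3) and \cite{AN} for (R4). The use of polynomial approximation in the next proof is modeled on Serre's argument in \cite{Se}.

\begin{lemma}\label{le-subh}
The function $c$ is subharmonic.
\end{lemma}

\begin{proof}
As an infimum of continuous functions, $c$ is upper semi-continuous. Let $D$ be a closed disc in the strip and $f$ a polynomial with $c<\Re f$ on $\partial D$. We must show the same inequality at an interior point $\theta_0$. Subtracting $\Re f$ from $F$, we may assume $f=0$. Let $X:=\{(z,\theta):F<0\}$, with fibers $X_\theta\subset\Omega$. Then $c(\theta)<0$ means that $\sigma$ bounds in $X_\theta$. The maximum principle gives $\sigma\times D\subset X$.

Suppose that $\sigma$ does not bound in $X_{\theta_0}$. By (R4) and (R2) there is a closed holomorphic $(m-1)$-form on $X_{\theta_0}$ whose integral over $\sigma$ is not zero. Extending its coefficients by (R3), we obtain forms $\alpha_\theta$ on $X_\theta$ with coefficients holomorphic on $X$. As $d_z\alpha_{\theta_0}=0$, we have $d_z\alpha_\theta=(\theta-\theta_0)\,w(z,\theta)\,dz$, with $w$ holomorphic on $X$. The function $G(\theta):=\int_\sigma\alpha_\theta$ is holomorphic near $D$, and $G(\theta_0)\ne0$.

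We cover $\partial D$ by finitely many closed arcs $A_l$ for which there are chains $\Gamma_l$ with $\partial\Gamma_l=\sigma$ and $\Gamma_l\times A_l\subset X$. Then
$$
\frac{G(\theta)}{\theta-\theta_0}=\int_{\Gamma_l}w(z,\theta)\,dz\,,\qquad\theta\in A_l\,.
$$
If $w$ is replaced by a polynomial, the right hand side equals the integral over $\Gamma$, which is a polynomial in $\theta$ independent of $l$. By (R1), $G(\theta)/(\theta-\theta_0)$ is thus a uniform limit of polynomials on $\partial D$. Integrating over $\partial D$ we find $G(\theta_0)=0$, a contradiction.
\end{proof}

\noindent
From now on $\partial_\theta$ and primes on functions of $\theta$ denote derivatives along the real axis.

\begin{lemma}\label{le-der}
(i) If $c\ge-M$, then a minimax point exists.

\noindent
(ii) For almost every real $\theta$ with $c(\theta)\ge-M$, the derivative $c'(\theta)$ exists and equals $\partial_\theta F(z,\theta)$ at \emph{every} minimax point $z$.
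\end{lemma}

\begin{proof}
Let $\theta_0\in\RR$ and $c_0:=c(\theta_0)\ge-M$. Assume that $\partial_\theta F(z,\theta_0)=\mu$ at all minimax points $z$. We claim that $c'(\theta_0)=\mu$.

Let $\ve>0$. By Lemma~\ref{le-PS} there is $\ve_1\in(0,1/4)$ such that $|\partial_\theta F-\mu|\le\ve$ whenever $|\theta-\theta_0|$, $|F-c_0|$, and $|\nabla F|$ are at most $\ve_1$. Furthermore, \eqref{Phi-large} and \eqref{gradF} give $|\partial_\theta F|\le C(1+|Eu|)\le C'(1+|\nabla F|)$. Pick $\chi\in C_0^\infty((-\frac12,\frac12))$ equal to $1$ on $[-\ve_1,\ve_1]$, and consider, for $\delta>0$,
$$
\frac{dz}{d\theta}=-\chi(F-c_0)\,\frac{(\partial_\theta F-\mu)\,\nabla F}{|\nabla F|^2+\delta}\,.
$$
This vector field is bounded and vanishes near $\sigma$ and near $\partial\Omega$. Its flow therefore consists of diffeomorphisms of $\Omega$ which permute the chains with boundary $\sigma$. Where $|F-c_0|\le\ve_1$, we have
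$$
\Big|\frac{dF}{d\theta}-\mu\Big|=\frac{\delta\,|\partial_\theta F-\mu|}{|\nabla F|^2+\delta}\le\ve
$$
along the flow, provided that $\delta$ is small. Let $\theta$ be close to $\theta_0$ and put $\mu_\pm:=\mu(\theta-\theta_0)\pm\ve|\theta-\theta_0|$. It follows that the flow from $\theta_0$ to $\theta$ maps $\{F\le c_0+s\}$ into $\{F\le c_0+s+\mu_+\}$, for $0<s<\ve_1/2$, and maps $\{F\ge c_0\}$ into $\{F\ge c_0+\mu_-\}$. Hence $\mu_-\le c(\theta)-c_0\le\mu_+$, which proves the claim.

If there were no minimax point, the claim would apply to a constant curve with every $\mu$. This proves (i). For (ii) it remains to discard those $\theta$ for which two critical points $z,z'$ have the same value of $F$ but different values of $\partial_\theta F$. Put $G:=F(z,\theta)-F(z',\theta)$. Every such triple $(z,z',\theta)$ is a critical point of the coordinate $\theta$ on the smooth hypersurface $\{G=0,\ \partial_\theta G\ne0\}$. By Sard's theorem these $\theta$ form a null set.
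\end{proof}

\begin{proposition}\label{prop-weak}
Assume that $c\le M$ on the strip and $c(0)\ge-M$, and let $s>0$. Consider the set of $\theta\in[0,2\pi]$ such that $c(\theta)\ge-M$ and $|\partial_\theta F(z,\theta)|>s$ at some minimax point $z$. Its measure is at most $C_*M/s$, where $C_*$ is an absolute constant.
\end{proposition}

\begin{proof}
The subharmonic functions $v\le1$ on the strip with $v(0)\ge-1$ form a bounded set in $L^1_{\mathrm{loc}}$. We apply this to $c/M$. On the rectangle $Q:=(-1,8)+i(-\frac12,\frac12)$ we obtain a Riesz decomposition
$$
c(\theta)=c_{\mathrm{harm}}(\theta)+\int_Q\log|\theta-w|\,d\mu(w)\,,
$$
where $\mu\ge0$, $\mu(Q)\le CM$, and $|c_{\mathrm{harm}}'|\le CM$ on $[0,7]$, with an absolute constant $C$. On the real line, the derivative of $\log|\theta-w|$ is $\pi$ times the Hilbert transform of the Poisson measure of $w$, which is a point mass if $w$ is real. Hence the difference quotient of step $\delta>0$ of the above integral is $\pi$ times the Hilbert transform of a function in $L^1\cap L^2$ with $L^1$-norm $\mu(Q)$. Kolmogorov's weak type inequality yields
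$$
\big|\{\theta\in[0,2\pi]:|c(\theta+\delta)-c(\theta)|>s\delta\}\big|\le C_*M/s\,,\qquad0<\delta<1/2\,.
$$
By Fatou's lemma the same bound holds for the set where $c'$ exists and $|c'|>s$. Now we apply Lemma~\ref{le-der}(ii).
\end{proof}

\section{Evaluation of the saddle point contribution}\label{sec-saddle}

\noindent
Fix $V\in\sV$ and $\rho_-\in\RR^{2d}$. Let $q_w$ solve \eqref{Newton} with $q_w(0)=w$ and $\dot q_w(0)=p_-+i(w-x_-)$. The map $Z(w):=\dot q_w(T)+iq_w(T)$ is holomorphic on the open set of those $w\in\CC^d$ for which $q_w$ exists up to time $T$. The trajectories correspond to the solutions of $Z(w)=p_++ix_+$, and
\begin{equation}\label{detZ}
\partial_wq_w=J\,,\qquad\det Z'(w)=(2i)^d\cJ(q_w)\,.
\end{equation}
In particular, a trajectory with $\cJ\ne0$ continues uniquely to nearby data.

We call $(V,\rho)\in\sV\times\RR^{4d}$ \emph{regular} if there are a trajectory $q$ with $\cJ(q)\ne0$, an integer $\nu\ne0$, and a neighborhood of $(V,\rho)$ in $\sV\times\RR^{4d}$ on which \eqref{asymp} holds uniformly, with a complete expansion, for every $\Sigma$ and with the continuation of $q$. The regular data form an open set. Our theorems assert that $(V,\rho)$ is regular for almost every $\rho$.

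\begin{lemma}\label{le-Sard}
For almost every $\rho_+\in\RR^{2d}$, all trajectories satisfy $\cJ\ne0$, and their actions have pairwise distinct imaginary parts.
\end{lemma}

\begin{proof}
The first statement is Sard's theorem for $Z$. Trajectories with $\cJ\ne0$ are described by countably many local inverses of $Z$. On each of these branches the first variation of $S$ gives
$$
\nabla_{x_+}\Im S=x_+-\Re q(T)\,,\qquad\nabla_{p_+}\Im S=-\Im q(T)\,.
$$
This gradient determines $q(T)$, hence $\dot q(T)$ by \eqref{BC}, hence $q$. Therefore, on the open set where two branches differ, their values of $\Im S$ agree only along a smooth hypersurface.
\end{proof}

\begin{proposition}\label{prop-saddle}
Let $(V,\rho)\in\sP$ be real with $c\ge-M$. Assume that $\rho_+$ is as in Lemma~\ref{le-Sard} and that every minimax point satisfies $|\Im z|_\infty<R$. Then $(V,\rho)$ is regular. For all nearby real data, the trajectory in \eqref{asymp} satisfies
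\begin{equation}\label{maxmin}
\Im S(q)=\max_{\partial\Gamma'=\sigma}\ \min_{\Gamma'+\Gamma_\infty}\Im\Phi\,.
\end{equation}
\end{proposition}

\begin{proof}
By Lemmata~\ref{le-crit}, \ref{le-der}(i), and~\ref{le-Sard} there is exactly one minimax point $z_\star$, and $q:=q_{z_\star}$ is a trajectory with $\cJ(q)\ne0$.

We first compute the Hessian. Evaluating \eqref{gradPhi} at $z_j=q_w(t_j)$ and differentiating in $w$, we see that $\Phi''(z_\star)$ maps the block column $(J(t_0),\dots,J(t_n))$ to $(0,\dots,0,Z')$. As $J(t_0)=1$, we may replace the first block column of $\Phi''$ by $(0,\dots,0,Z')$ without changing the determinant. Moving this column to the last place produces the sign $(-1)^{nd}$ and a block triangular matrix. With \eqref{detZ} we obtain
\begin{equation}\label{Hess}
\det\Phi''(z_\star)=(2i)^d\cJ(q)\prod_{j=1}^n\det(-\partial_x\partial_yS_j)\ne0\,.
\end{equation}

By the holomorphic Morse lemma there are coordinates $\zeta$ near $z_\star$ with $\Phi=S(q)+i\zeta^2$, so that $F=c-|\Re\zeta|^2+|\Im\zeta|^2$. Lemma~\ref{le-PS} provides the Palais--Smale condition. It also shows that $z_\star$ is the only critical point in $\{|F-c|\le\delta\}$, for small $\delta\in(0,1)$. By the handle attachment theorem of Morse theory \cite{Pa}, the group $H_m(\{F\le c+\delta\},\{F\le c-\delta\};\ZZ)$ is generated by the disc $D:=\{\zeta\in\RR^m:\zeta^2\le\delta\}$.

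Choose a chain $\Gamma'$ in $\{F\le c+\delta\}$ with $\partial\Gamma'=\sigma$. Since $F\le-M-1$ on $\sigma$, it is a relative cycle. Hence, up to a boundary,
$$
\Gamma'=\nu D+\Gamma'',\qquad\nu\in\ZZ\,,\quad\Gamma''\subset\{F\le c-\delta\}\,.
$$
If $\nu$ were zero, then $\partial\Gamma''=\sigma$, contrary to the definition of $c$. Thus $\nu\ne0$.

On $\Gamma''$ and $\Gamma_\infty$ we have $\Im\Phi\ge\Im S(q)+\delta$. In view of \eqref{contour}, their contribution to \eqref{K-int} is exponentially small relative to $e^{iS(q)/h}$. On $D$, Laplace's method gives a complete expansion,
$$
\int_De^{i\Phi/h}a\,dz=\pm\frac{(2\pi ih)^{m/2}\,e^{iS(q)/h}}{(\det\Phi''(z_\star))^{1/2}}\,\big(a(z_\star;0)+\bigO(h)\big)\,.
$$
By Lemma~\ref{le-short}(ii), $a(z_\star;0)=\prod_j\det(-\tau\partial_x\partial_yS_j)^{1/2}\,\fs(T)$. Inserting this and \eqref{Hess} into \eqref{K-int}, and absorbing the sign into $\nu$, we get \eqref{asymp}.

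For nearby real data we use the same chains $\Gamma''$ and $\Gamma_\infty$. The critical point, the Morse chart, and the disc vary continuously with the data. Up to a boundary, the new disc differs from $D$ by a thin cylinder near $\partial D$. On this cylinder and on $\Gamma''+\Gamma_\infty$, the function $\Im\Phi$ still exceeds its critical value by at least $\delta/2$. So the expansion is uniform, with the same $\nu$. The contour just described attains the value $\Im S(q)$ in \eqref{maxmin}. A larger value is impossible by \eqref{K-int} and \eqref{asymp}.
\end{proof}

\section{Confinement of the minimax points}\label{sec-conf}

\subsection{Gaussian families of potentials}

Let $\sE$ be a real separable Banach space with a centered Gaussian measure. Let $g\mapsto V_g$ be a holomorphic map from $\sE+i\sE$ to $\sV_\CC$ which is bounded on bounded sets, in each norm $\|\cdot\|_r$, and sends $\sE$ into $\sV$. We choose $\rho_+\in\RR^{2d}$ standard Gaussian and independent of $g$. We denote the law of $\omega=(g,\rho_+)$ by $\PP$ and put $\|\omega\|:=\max\{\|g\|,|\rho_+|\}$.

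Given $g$ and a path $q$ with imaginary part $\eta$, we define a linear functional of $\tilde\omega=(\tilde g,\tilde x,\tilde p)$ by
\begin{equation}\label{def-ell}
\ell_q(\tilde\omega):=\Im\int_0^T(\partial_{\tilde g}V_g)(t,q(t))\,dt+\tilde p\cdot\eta(T)-\tilde x\cdot\dot\eta(T)\,.
\end{equation}
Its standard deviation under $\PP$ is denoted by $\|\ell_q\|_2$. If $z$ is a critical point of $F$, then $\dot\eta(T)=x_+-\Re z_n$ for $q=q_z$. Together with \eqref{var} this shows that $\ell_{q_z}(\tilde\omega)$ is the derivative of $F(z)$ with respect to $\omega$ in the direction $\tilde\omega$.

\begin{proposition}\label{prop-Gauss}
Let $0<\ve<1/4$ and $B,B'\ge1$. There is $\lambda>0$, depending only on $\ve,B,B',d,T$, with the following property. Assume that $|\rho_-|\le B$, that $\PP(\|\omega\|>B)\le\ve$, and that
\begin{equation}\label{B-prime}
|V_g|+|\nabla V_g|\le B'\ \text{ on }[0,T]\times\RR^d,\quad\text{if }\ \|\Re g\|,\|\Im g\|\le3B\,.
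\end{equation}
Let $R\ge2$ be arbitrary. Then, outside an event of probability at most $3\ve$, we have $\|\omega\|\le B$ and one of the following holds:
\begin{enumerate}
\item[(i)] $(V_g,\rho)$ is regular.
\item[(ii)] $(V_g,\rho)$ has an $R$-broken trajectory $q$ with $\|\ell_q\|_2\le\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{le-mean} and Markov's inequality we can choose $M\ge TB'+1+19B^2$, depending only on $\ve,B,B',d,T$, such that
\begin{equation}\label{event1}
\PP\big(\|\omega\|\le B,\ \Lambda(V_g,\rho)<-M\big)\le\ve\,.
\end{equation}
We set $s:=2C_*M/\ve$ and $\lambda:=4s$. Given $R$, we choose $b$ such that $\sP$ contains all data with $\|\Re\omega\|,\|\Im\omega\|\le3B$. We then fix $n$, $L$, and $F$ as before. By \eqref{c-upper} and \eqref{B-prime} we have $c\le M$ for all these data.

Let $\sN$ be the set of real pairs $(\omega,\tilde\omega)$ with $\|\omega\|,\|\tilde\omega\|\le B$ such that $c(\omega)\ge-M$ and some minimax point $z$ of $\omega$ satisfies $|\ell_{q_z}(\tilde\omega)|>s$. This is a Borel set, since $c$ is upper semi-continuous, $F$ and its derivatives are continuous, and $\Omega$ is a countable union of compact sets. We put
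$$
\omega_\theta:=\omega\cos\theta+\tilde\omega\sin\theta\,.
$$
For real $\theta$, the maps $(\omega,\tilde\omega)\mapsto(\omega_\theta,\omega_\theta')$ form a group of rotations preserving $\PP\otimes\PP$. Consider an orbit meeting $\sN$ and start it at a point of $\sN$. For $|\Im\theta|<1$, the real and imaginary parts of $\omega_\theta$ then have norm at most $\sqrt2\cosh(1)B<3B$. So Proposition~\ref{prop-weak} applies, and the orbit spends a time of at most $C_*M/s$ per period in $\sN$. Fubini's theorem gives
$$
(\PP\otimes\PP)(\sN)\le C_*M/s=\ve/2\,.
$$
Now suppose that $\|\omega\|\le B$, $c(\omega)\ge-M$, and $\|\ell_{q_z}\|_2>\lambda$ for some minimax point $z$. Since $\ell_{q_z}$ is Gaussian, $|\ell_{q_z}(\tilde\omega)|\le s$ has probability at most $1/4$. Hence the section of $\sN$ over $\omega$ has probability at least $3/4-\ve>1/2$. It follows that these $\omega$ lie in an event of probability at most $\ve$.

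We remove this event, the one in \eqref{event1}, the event $\|\omega\|>B$, and the null set of Lemma~\ref{le-Sard}. For the remaining $\omega$ we have $c\ge-M$ by \eqref{c-lower}, and $\|\ell_{q_z}\|_2\le\lambda$ at all minimax points. If one of them satisfies $|\Im z|_\infty\ge R$, then Lemma~\ref{le-crit} gives (ii). Otherwise Proposition~\ref{prop-saddle} gives (i).
\end{proof}

\subsection{Shaken potentials}\label{ssec-shaken}

\begin{proof}[Proof of Theorem~\ref{thm-shaken}]
We take $\sE=C([0,T],\RR^d)$ with the Wiener measure and $V_g(t,x):=V(t,x-\kappa g(t))$. Fix $\rho_-$ and $\ve$, and choose $B\ge1+|\rho_-|$ with $\PP(\|\omega\|>B)\le\ve$. Since $V$ is bounded on every tube, \eqref{B-prime} holds with some $B'$. Let $\lambda$ be given by Proposition~\ref{prop-Gauss}.

Along a broken trajectory $\dot\eta$ is continuous, and $\ddot\eta=-\Im\nabla V_g(t,q)$ except at finitely many times. The first term in \eqref{def-ell} therefore equals
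$$
\kappa\int_0^T\tilde g\cdot\ddot\eta\,dt=\kappa\int_0^T\big(\dot\eta(T)-\dot\eta(t)\big)\cdot d\tilde g(t)\,,
$$
and we obtain
$$
\|\ell_q\|_2^2=\kappa^2\int_0^T|\dot\eta(T)-\dot\eta(t)|^2\,dt+|\eta(T)|^2+|\dot\eta(T)|^2.
$$
Thus $\|\ell_q\|_2\le\lambda$ implies $\max|\eta|\le\lambda(1+T+\sqrt T/\kappa)$. If $R$ exceeds this number, property (c) excludes alternative (ii). Hence $(V_g,\rho)$ is regular with probability at least $1-3\ve$. As $\ve$ and $\rho_-$ are arbitrary and the regular data form an open set, Fubini's theorem completes the proof.
\end{proof}

\subsection{Generic smooth potentials}\label{ssec-generic}

For Theorem~\ref{thm-generic} we need random perturbations which are small with all their time derivatives. We use a trigonometric polynomial which is negligible on $\TT_{R-1}$, but large and rapidly varying at the edge of $\TT_R$.

Let $k\in\NN$, $N:=k^8$, $\delta:=T/N$, and $I_l:=[(l-1)\delta,l\delta]$, for $1\le l\le N$. Fix $0\le\chi\in C_0^\infty((0,1))$ with integral $1$ and put $\chi_l(t):=\delta^{-1}\chi(t/\delta-l+1)$. With $\alpha:=ke^{-kR}$ we define
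$$
W_g(t,x):=\alpha\sum_{l=1}^N\sum_{j=1}^d\chi_l(t)\,\big(g_{lj}\cos kx_j+g_{lj}'\sin kx_j\big)\,.
$$
The $2dN$ coefficients are independent standard Gaussians, and $\|g\|$ is their maximal modulus \emph{divided by $k$}. For fixed $R\ge2$, $B$, and $j$, we have, as $k\to\infty$,
\begin{equation}\label{W-small}
\PP(\|g\|>1)\to0\,,\qquad\sup_{\|\Re g\|,\|\Im g\|\le3B}\|\partial_t^jW_g\|_{R-1}\to0\,.
\end{equation}
Indeed, the supremum is bounded by a polynomial in $k$ times $e^{-k}$.

\begin{lemma}\label{le-wall}
Let $V\in\sV$, $B,\lambda>0$, $R\ge\lambda+2$, and $V_g:=V+W_g$. If $k$ is sufficiently large, then no $\omega$ with $\|\omega\|\le B$ admits an $R$-broken trajectory with $\|\ell_q\|_2\le\lambda$.
\end{lemma}

\begin{proof}
Suppose that $q=\xi+i\eta$ is such a path. Constants may depend on $V,B,\lambda,R,d,T$, but not on $k$, $\omega$, or $q$. We have $\Im\cos kq_j=-\sin(k\xi_j)\sinh(k\eta_j)$ and $\Im\sin kq_j=\cos(k\xi_j)\sinh(k\eta_j)$. Hence the assumption reads
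\begin{equation}\label{G-bd}
\sum_{l,j}|G_{lj}|^2+|\eta(T)|^2+|\dot\eta(T)|^2\le\lambda^2,\quad
G_{lj}:=\alpha\int\chi_l\,e^{ik\xi_j}\sinh(k\eta_j)\,dt\,.
\end{equation}
In particular $|\eta(T)|\le R-2$. By (b) we get $\dot\xi(T)=p_++\eta(T)$, whence $|\dot q(T)|\le B+2\lambda$. By (c) there is a last time $t_\star<T$ at which $|\eta|_\infty=R$, and $\dot q$ is continuous on $(t_\star,T]$. For large $k$, let $t'\in[t_\star,T)$ be minimal such that $|\dot q|\le k^{13/2}$ on $(t',T]$.

On any interval of length at most $2\delta$ in $[t',T]$, the function $kq$ varies by $\bigO(k^{-1/2})$. For $I_l\subset[t',T]$ we put $m_{lj}:=\alpha\max_{I_l}\cosh(k\eta_j)$. We freeze the integrand of $G_{lj}$, apart from $\chi_l$, at a point where this maximum is attained. Since $|\sinh|\ge\cosh-1$, this gives $|G_{lj}|\ge m_{lj}-\alpha-\bigO(k^{-1/2})\,m_{lj}$. Thus, for large $k$,
\begin{equation}\label{m-bd}
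m_{lj}\le2\,(|G_{lj}|+\alpha)\,.
\end{equation}
The coefficients of $W_g$ are bounded by $Bk$. Hence the integral of $|\nabla W_g(t,q)|$ over such an $I_l$ is at most $2Bk^2\sum_jm_{lj}$. The part of $[t',T]$ not covered by these intervals lies in a single $I_l$, and it contributes at most $2Bdk^2\alpha\cosh(kR)=\bigO(k^3)$. Moreover, $\nabla V(t,q)=\bigO(1)$ on $[t_\star,T]$. Integrating \eqref{Newton} and using \eqref{G-bd}, \eqref{m-bd}, and the Cauchy--Schwarz inequality, we find
$$
|\dot q|\le Ck^2\big(\sqrt N+N\alpha+k\big)=\bigO(k^6)\qquad\text{on }(t',T]\,.
$$
For large $k$, the minimality of $t'$ now forces $t'=t_\star$.

Between $t_\star$ and $T$ the quantity $|\eta|_\infty$ drops by at least $2$. The velocity bound thus gives $t_\star+2\delta<T$, and $[t_\star,t_\star+2\delta]$ contains some $I_l$. Choose $j$ with $|\eta_j(t_\star)|=R$. Then $m_{lj}\ge\alpha\cosh(kR-1)\ge k/(2e)$. This contradicts the bound $m_{lj}\le2(\lambda+\alpha)$ from \eqref{m-bd}, for large $k$.
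\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-generic}]
For $j\in\NN$, let $\mu_j(V)$ be the measure of the set of $\rho$ with $|\rho|\le j$ for which $(V,\rho)$ is not regular. By Baire's theorem it suffices to show that $\{\mu_j<1/j\}$ is open and dense in $\sV^\infty$. It is open, because a compact set of regular $\rho$ remains regular when $V$ is changed slightly.

To prove density we fix $V\in\sV^\infty$, a neighborhood of $V$ defined by finitely many semi-norms $\|\partial_t^l\cdot\|_r$, and $\ve\in(0,1/4)$. We choose $B\ge j$ with $\PP(|\rho_+|>B)\le\ve/2$, and we set $B':=1+\sup_{[0,T]\times\RR^d}(|V|+|\nabla V|)$. These numbers determine $\lambda$ in Proposition~\ref{prop-Gauss}. Next we put $R:=\max\{\lambda,r\}+2$, and finally we take $k$ large.

By \eqref{W-small}, the family $V_g=V+W_g$ then fulfills the assumptions of Proposition~\ref{prop-Gauss}. Moreover, $V_g$ lies in the given neighborhood with probability at least $1/2$. Lemma~\ref{le-wall} excludes alternative (ii). So, for every $|\rho_-|\le j$, the data $(V_g,\rho)$ are regular with probability at least $1-3\ve$. We integrate over $\rho_-$ and use that the density of $\rho_+$ is bounded below on $\{|\rho_+|\le j\}$. This shows that the expectation of $\mu_j(V_g)$ is at most $C_j\ve$, where $C_j$ depends only on $j$ and $d$. Hence some $V_g$ in the given neighborhood satisfies $\mu_j(V_g)\le2C_j\ve$, which is less than $1/j$ for small $\ve$.
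\end{proof}

\appendix

\section{Proof of Lemma~\ref{le-short}}\label{app-short}

\noindent
We shift the time so that $I=[0,\tau]$.

\smallskip\noindent
(i): Let $G$ be the Dirichlet Green function of $-d^2/dt^2$ on $I$. The boundary value problem reads $\gamma=\gamma_0+\int_IG(\,\cdot\,,s)\nabla V(s,\gamma(s))\,ds$, and $\int_IG(t,s)\,ds\le\tau^2/8$. Paths with $|\gamma-\gamma_0|\le1$ stay in $\TT_{r+3}$, where the derivatives of $V$ are bounded. For small $\tau$, the contraction principle gives a unique solution, holomorphic in $(x,y,V)$, with $\gamma-\gamma_0=\bigO(\tau^2)$ and $\dot\gamma-\dot\gamma_0=\bigO(\tau)$. Since $\int_I\dot\gamma_0\cdot(\dot\gamma-\dot\gamma_0)\,dt=0$, we obtain \eqref{S-short}.

\smallskip\noindent
(ii): We write $S_{[0,t]}=(x-y)^2/2t+\vp(t,x,y)$ and regard $y\in\TT_r$ as a parameter. By the Hamilton--Jacobi equation, $(2\pi iht)^{-d/2}e^{iS_{[0,t]}/h}a$ solves the Schr\"odinger equation if and only if
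\begin{equation}\label{eq-a}
\partial_ta+\frac{x-y}t\cdot\nabla a-\frac{ih}2\Delta a=L_ta\,,\qquad
L_t:=-\nabla\vp\cdot\nabla-\tfrac12\Delta\vp-i\Sigma\,.
\end{equation}
The evolution operator of the left hand side is
$$
(Q_{t,s}f)(x):=\big(e^{ih\frac{s(t-s)}{2t}\Delta}f\big)\big(y+\tfrac st(x-y)\big)\,,\qquad0<s\le t\,.
$$

To estimate it we use Sj\"ostrand's algebra \cite{Sj2}. This is the Banach space $X$ of all sums $f=\sum f_j$ on $\RR^d$ such that each $\hat f_j$ is supported in some ball of radius $1$, normed by the infimum of $\sum\|f_j\|_\infty$. Translations and the maps $f\mapsto f(\vartheta\,\cdot\,)$, $0<\vartheta\le1$, do not increase this norm. A uniform partition of unity in frequency shows that $C_b^{2d}\subset X$ and that multiplication is bounded on $X$. On a function with spectrum in the unit ball about $\xi_0$, the operator $e^{i\vartheta\Delta}$ acts through the multiplier $e^{-i\vartheta\xi^2}\phi(\xi-\xi_0)$, with a fixed cut-off $\phi$. The $L^1$-norm of its kernel does not depend on $\xi_0$. So $e^{i\vartheta\Delta}$ is uniformly bounded on $X$, for $|\vartheta|\le1$.

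For $r\le r'\le r+1$, let $X_{r'}$ consist of the functions $f$ on $\TT_{r'}$ such that $\zeta\mapsto f(\,\cdot+\zeta)$ is a bounded holomorphic map from $\TT_{r'}$ to $X$. Since tubes are convex, $Q_{t,s}$ is uniformly bounded on $X_{r'}$. The coefficients of $L_t$ are bounded in $X_{r+1}$, because $\vp$ and $\Sigma$ are bounded on $\TT_{r+2}$. By Cauchy's estimate, $L_t:X_{r'}\to X_{r''}$ has norm at most $C/(r'-r'')+C_\Sigma$, for $r''<r'$, where $C$ is independent of $\Sigma$. We now define
$$
a(t):=\sum_{N=0}^\infty\ \int_{0<s_1<\dots<s_N<t}Q_{t,s_N}L_{s_N}\cdots Q_{s_2,s_1}L_{s_1}1\;ds\,.
$$
Applying $\partial_h^j$ to the $N$-th term produces at most $N^j$ terms, each with $2j$ additional derivatives in $x$. We spend the width $1/(N+2j)$ on each derivative. The result is bounded in $X_r$ by
$$
N^j\,\big(C(N+2j)+C_\Sigma\big)^{N+2j}\,t^N/N!\,,
$$
with new constants of the same kind. If $Ce\tau_0<1$, these bounds are summable for all $j$ and $\Sigma$. Thus $a$ has the asserted regularity, is holomorphic in $y$ as well, solves \eqref{eq-a}, and equals $1+\bigO(t)$.

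Fix $h>0$ and $f\in C_0^\infty(\RR^d,\CC^{d_*})$. Applying our kernel to $f$ gives
$$
\psi(t,x)=\big[e^{ith\Delta/2}\big(e^{i\vp(t,x,\cdot)/h}a(t,x,\cdot\,)f\big)\big](x)\,.
$$
By Cauchy's estimates $e^{i\vp/h}a\to1$ in $C_b^\infty(\RR^{2d})$, as $t\searrow0$, so that $\psi(t)\to f$ uniformly. Integration by parts in $y$ shows that $\psi$ and the derivatives occurring in the equation decay rapidly in $x$, uniformly in $t$ away from the support of $f$. Hence $\psi$ is an $L^2$-solution with initial value $f$, that is, $\psi(t)=U_h(t,0)f$.

Finally, let $h=0$ and let $x,y$ be real. Along $\gamma$, equation \eqref{eq-a} reads $\frac d{dt}a=-(\frac12\Delta\vp+i\Sigma)\,a$. Let $Y$ solve the Jacobi equation along $\gamma$ with $Y(0)=0$ and $\dot Y(0)=1$. By \eqref{var} we have $\partial_x^2S_{[0,t]}=\dot YY^{-1}$ and $\det(-\partial_x\partial_yS_{[0,t]})=1/\det Y$. Hence $\Delta\vp=\frac d{dt}\log\det(Y/t)$, which gives the formula for $a_I(x,y;0)$. It extends to complex $x,y$ by analyticity.\qed

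\end{document}
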